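\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\def\bbE{\mathbb{E}}
\def\bbP{\mathbb{P}}
\def\bbR{\mathbb{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Round lower bounds for randomized set agreement\\ with flip interventions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $k$-set agreement, $n$ processes must decide on at most $k$ of their inputs although $t$ of them may crash. The synchronous round complexity is known for deterministic protocols. For randomized protocols facing an adaptive, fully informed adversary, the classical lower bound covers only consensus, the case $k=1$. In this paper, we determine the randomized complexity for all $k$ up to logarithmic factors: it is $\widetilde\Theta(1+t/\sqrt{nk})$. We prove that every protocol needs $\Omega\big(t/\sqrt{nk\log(2n)\log(2k)}\big)$ rounds, even if it has to succeed only with probability above $n^{-2}$. We then give a protocol that matches this bound up to a factor $O(\sqrt{\log(2k)})$ when $t\ge n^{\varepsilon}\sqrt{nk}$, and hence up to a constant for each fixed $k$. The lower bound uses flip interventions, a device from causal inference that keeps the natural value of a variable unless an independent uniform draw falls below a weight. Flips let us choose coins that favor the protocol across a whole $k$-dimensional family of executions, in such a way that a few crashes conceal the differences between neighboring choices. Sperner's lemma then applies.
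\end{abstract}

\section{Introduction}

Set agreement is a standard test of what a distributed system can compute in the presence of faults. Each of $n$ processes has an input, up to $t$ processes may crash, and the others must decide on at most $k$ distinct inputs \citep{chaudhuri}. The case $k=1$ is consensus. In synchronous systems with $n\ge t+k+1$, deterministic protocols need exactly $\lfloor t/k\rfloor+1$ rounds \citep{chlt}. The lower bound arranges executions on a triangulated $k$-simplex and applies Sperner's lemma.

Randomization reduces the number of rounds, even against an adversary that sees every coin before choosing whom to crash. For consensus, \citet{bjbo} proved a lower bound of $\Omega(t/\sqrt{n\log n})$ expected rounds, and gave a protocol that attains it when $t$ is linear in $n$. Related results cover asynchronous consensus \citep{aspnes,ac} and omission faults \citep{hko}. For Byzantine faults, \citet{efron} recently proved a lower bound of $\Omega(t^2/(n\log n))$, within logarithmic factors of the protocol of \citet{dp}. For $k\ge2$, there are randomized protocols in asynchronous models \citep{mr,censor}. However, we know of no lower bound on the expected number of synchronous rounds that grows with $t$.

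The existing techniques do not combine directly. Sperner's lemma finds a bad crash schedule for each fixed table of coins, but that schedule depends on coins that have not yet been tossed. The argument of Bar-Joseph and Ben-Or respects time, but it follows a path between two possible decisions, whereas set agreement calls for a $k$-dimensional argument. Finally, the attacks of \citet{hkh} and \citet{efron} replace the coins of faulty processes. A crash can only conceal a coin.

A useful tool comes from causal inference. \citet{mcclean} showed that weighting a population can be carried out by a \emph{flip intervention}, which keeps each unit's natural treatment unless an independent uniform variable falls below the unit's weight. The worlds being compared then differ only on the selected units, whose expected number is the total weight. Moreover, the weights can be chosen to accommodate any failure of overlap. We apply this device to coins. Our worlds are nearby distributions of coins, and flipping a coin will mean crashing its owner.

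\subsection{Structure of the paper and our contributions}

Section~\ref{sec:single} treats a single round. We use flips to prove a selection theorem: across a $k$-dimensional family of objectives, one can choose coins that are almost as good as average for each objective, while neighboring choices differ in only $\widetilde O(\sqrt{nk})$ coordinates.

Section~\ref{sec:setup} describes the model, and Section~\ref{sec:lower} gives our main result, the lower bound for $k$-set agreement. Section~\ref{sec:upper} gives a nearly matching protocol. Table~\ref{tab} compares these bounds with earlier ones, and Section~\ref{sec:discussion} discusses the gaps that remain. Proofs are in the appendix.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Protocols} & \textbf{Rounds} & \textbf{Reference}\\
\midrule
Deterministic & $\lfloor t/k\rfloor+1$ & \citet{chlt}\\
Randomized, $k=1$ & $\Theta(\sqrt{n/\log n})$ & \citet{bjbo}\\
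Randomized, any fixed $k$ & $\Theta(\sqrt{n/\log n})$ & this paper\\
Randomized, all $k$ & $\widetilde\Theta(\sqrt{n/k})$ & this paper\\
\bottomrule
\end{tabular}
\caption{Round complexity of $k$-set agreement with $t=\lfloor n/2\rfloor$ adaptive crashes and $k<n/2$.}
\label{tab}
\end{table}

\subsection{Mathematical notation}

Throughout, $1\le k<n$ and $1\le t<n$. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and tildes hide powers of $\log n$. The Euclidean norm is $|\cdot|$ and the Frobenius norm is $\|\cdot\|_F$. The letter $Z$ denotes a standard Gaussian vector, and $\mu(G)$ is the mean of a function $G$ under a law $\mu$.

Let $\Delta$ be the standard simplex with corners $0,\dots,k$, and let $\supp(\theta)$ be the set of positive coordinates of $\theta\in\Delta$. Given a triangulation of $\Delta$, we identify each face with its vertex set and write $\lambda_u(\theta)$ for the barycentric coordinate of $\theta$ at the vertex $u$. The \emph{carrier} of $\theta$ is the face $\{u:\lambda_u(\theta)>0\}$. Sperner's lemma states that if each vertex $u$ is given a color in $\supp(u)$, then some face has all $k+1$ colors.

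\section{Single-round flip interventions and the selection of coins}\label{sec:single}

Coins take values in a finite set $\Omega$. We add a blank symbol $\bot$ and put $\overline\Omega=\Omega\cup\{\bot\}$. A function on $\overline\Omega^n$ is \emph{monotone} if replacing a coordinate by $\bot$ never decreases it. Our main example is the largest value that an objective on $\Omega^n$ can reach when the blanks are filled in.

\begin{definition}[Flip intervention on coins]\label{def:flip}
Let $Y\in\overline\Omega^n$ be a random vector of natural values, and let $f_1,\dots,f_n:\Omega\to[0,1]$ be weights. Draw $V_1,\dots,V_n\sim\mathrm{Unif}(0,1)$ independently of each other and of $Y$. The flip intervention replaces $Y_j$ by $\bot$ if $Y_j\in\Omega$ and $V_j\le f_j(Y_j)$. Otherwise, it keeps $Y_j$.
\end{definition}

This is the intervention of \citet{mcclean} with target $\bot$, except that the weight may depend on the natural value. A suitable choice of weights merges a whole family of laws into one.

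\begin{proposition}[Flipping to the overlap]\label{prop:flip}
For each $j$, let $\{\mu_j^g:g\in B_j\}$ be a family of laws on $\overline\Omega$. Define its \emph{overlap law} by $\mu_j'(a)=\inf_{g\in B_j}\mu_j^g(a)$ for $a\in\Omega$, with the remaining mass on $\bot$. For any $g_j\in B_j$, the flip intervention with weights
\[
f_j(a)=1-\mu_j'(a)/\mu_j^{g_j}(a)
\]
turns $\mu^g=\bigotimes_j\mu_j^{g_j}$ into $\mu'=\bigotimes_j\mu_j'$. Consequently, $\mu'(G)\ge\mu^g(G)$ for every monotone $G$. The expected number of flips is $\sum_j\{\mu'_j(\bot)-\mu_j^{g_j}(\bot)\}$.
\end{proposition}

Proposition~\ref{prop:flip} is a form of the classical maximal coupling. What matters for us is that its output is again a product law, and that this law varies continuously when the family does. We can therefore apply it repeatedly, which leads to the main result of this section.

\begin{theorem}[Selection of coins]\label{thm:select}
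Let $P$ be a product law on $\Omega^n$ and $T$ a triangulation of $\Delta$. Suppose each vertex $u$ of $T$ has an objective $s_u:\Omega^n\to[0,1]$ with $P(s_u)\ge p$. Then there is a subdivision $T'$ of $T$, and for each vertex $w$ of $T'$ a vector $x(w)\in\Omega^n$ and a vertex $u(w)$ in the $T$-carrier of $w$, such that:
\begin{enumerate}
\item $s_{u(w)}\{x(w)\}\ge p-n^{-3}$ for every $w$;
\item for every face $\tau$ of $T'$, the vectors $x(w)$, $w\in\tau$, all agree outside a set of at most
\begin{equation}\label{eq:h}
h=C\sqrt{nk\log(2n)\log(2k)}
\end{equation}
coordinates, where $C$ is an absolute constant.
\end{enumerate}
\end{theorem}

The bound $h$ depends on neither the size of $\Omega$ nor the size of $T$. To prove the theorem, we round a continuous family of product laws to point masses in stages. Each stage generates the laws from a Gaussian vector and then removes nearly all the randomness from that vector, using the next lemma.

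\begin{lemma}[Localization with parameters]\label{lem:local}
Let $\Phi:\Delta\times\bbR^N\to\bbR^3$ be bounded, continuous, and Lipschitz in its second argument uniformly in the first. For every $\delta>0$ there are continuous maps $c:\Delta\to\bbR^N$ and $A:\Delta\to\bbR^{N\times N}$ such that, for all $\theta$,
\[
\|A(\theta)\|_F^2\le k+5\quad\text{and}\quad
\big|\bbE\,\Phi\{\theta,c(\theta)+A(\theta)Z\}-\bbE\,\Phi(\theta,Z)\big|\le\delta .
\]
\end{lemma}

Lemma~\ref{lem:local} leaves a mixture of nearby product laws, which Proposition~\ref{prop:flip} merges into one. Up to logarithms, each coin is flipped with probability at most the standard deviation left in its part of the Gaussian vector. The squares of these standard deviations sum to $O(k)$, so the expected number of flips is $\widetilde O(\sqrt{nk})$.

\begin{remark}
Lemma~\ref{lem:local} is modeled on the nearly $k$-dimensional pieces in the waist theorem of \citet{gromov}. Its proof uses a controlled version of the stochastic localization of \citet{eldan}, which \citet{klartag} applied to waist inequalities. Moving orthogonally to constraints, and fixing a constant fraction of the coordinates in each stage, are ideas from discrepancy theory \citep{lm}.
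\end{remark}

\section{Setup and background for randomized set agreement}\label{sec:setup}

Processes $1,\dots,n$ communicate in synchronous rounds over a complete network. In each round, every live process tosses a coin and sends a message to every process, including itself. Messages and local computation are unrestricted. We may therefore assume that a process sends its coin and its whole \emph{view}, which is initially its input and afterwards the list of messages it last received. Decisions are irrevocable and are functions of views.

\subsection{Model assumptions}

\begin{assumption}[Coins]\label{asmp:coins}
Coins are independent draws from a law on a finite set $\Omega$.
\end{assumption}

\begin{assumption}[Adaptive crashes]\label{asmp:adv}
In each round, the adversary sees the past and the current coins, but no future coins. It then crashes some processes and chooses which of their current messages arrive. Crashed processes take no further steps, all other messages arrive, and at most $t$ processes crash in total.
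\end{assumption}

Assumption~\ref{asmp:adv} is the model of \citet{bjbo}. Over a bounded number of rounds, Assumption~\ref{asmp:coins} also covers finite coins whose law depends on the view, since a process can toss one coin for each view it might have.

An execution \emph{succeeds by round $R$} if all processes live after round $R$ have decided, each of their decisions is some process's input, and they have at most $k$ distinct decisions. A protocol is \emph{always correct} if, in every execution, all decisions are inputs and at most $k$ are distinct. Its running time is the first round by which all live processes have decided. The \emph{round complexity} is the least worst-case expected running time of an always correct protocol, for an input set with at least $k+1$ elements.

\section{Multi-round lower bounds with flip interventions}\label{sec:lower}

We now apply Theorem~\ref{thm:select} once per round. The objective at a vertex is the protocol's chance of success against the best adversary, given the current coins. Crashing the processes on which neighboring vertices disagree then joins their executions into a single family.

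\begin{theorem}[Lower bound for set agreement]\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Under Assumptions~\ref{asmp:coins} and~\ref{asmp:adv}, let $R\ge0$ be an integer with
\[
R+1\le\frac{c\,t}{\sqrt{nk\log(2n)\log(2k)}} .
\]
Then for every protocol there are inputs in $\{0,\dots,k\}^n$ and an adversary under which the probability of success by round $R$ is at most $n^{-2}$.
\end{theorem}

\begin{corollary}\label{cor:lower}
The round complexity of $k$-set agreement is
\[
\Omega\left(1+\frac{t}{\sqrt{nk\log(2n)\log(2k)}}\right).
\]
\end{corollary}

Three points help to interpret these results.
\begin{enumerate}
\item \textbf{Errors do not help.} Theorem~\ref{thm:lower} applies to protocols that may give wrong answers. The adversary defeats them with probability close to one.
\item \textbf{The adversary only crashes.} The selected coins serve to refute the existence of a good protocol. The adversary that results is the optimal strategy in a finite game. It neither changes a coin nor sees a future one.
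\item \textbf{Relation to the classical proofs.} For $k=1$ we recover the order of the bound of \citet{bjbo}. Our family of executions follows the idea of \citet{chlt}. It uses $O(k)$ crashes per round for the topological argument, and $h$ more to reconcile the coins.
\end{enumerate}

\section{A nearly matching protocol}\label{sec:upper}

The upper bound assembles known ingredients. We split the processes into $k$ groups that each reach consensus, a standard approach to set agreement (see, e.g., \citealp{censor}). Each group uses the commit-or-adopt pattern \citep{benor,gafni} with a coin that is biased to one side, following \citet{bjbo}. To handle arbitrary inputs, a group runs many binary instances with the same coin.

\begin{algorithm}[Group protocol]\label{alg}
Fix $L\ge1$, and form $k$ groups of size $\lfloor n/k\rfloor$ or $\lceil n/k\rceil$. Messages in steps 1 and 2 go to the sender's group and also carry all inputs the sender knows.
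\begin{enumerate}
\item Send your input. There is one instance for each member $j$. Your bit in that instance is $1$ if you heard from $j$, and $0$ otherwise.
\item Repeat the following three-round phase, running all instances in parallel.
\begin{enumerate}
\item Send your bit. If all bits received equal $b$, propose $b$. Otherwise, abstain.
\item Send your proposal or abstention. If you receive a proposal $b$, set your bit to $b$. If every message received proposes $b$, also commit to $b$. Let $N_i$ be the number of members that you, process $i$, heard from.
\item Send one fair random bit. The \emph{phase coin} is $0$ if you receive fewer than $N_i/2-\sqrt{LN_i}$ ones, and $1$ otherwise. In each instance where you received no proposal, set your bit to the phase coin.
\end{enumerate}
\item Once you have committed in all instances, announce to all $n$ processes the input of the least $j$ for which you committed to $1$.
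\end{enumerate}
Every process decides on a value from the first round in which it hears an announcement.
\end{algorithm}

\begin{theorem}[Upper bound for set agreement]\label{thm:upper}
Let $\kappa=t/\sqrt{nk}$. Algorithm~\ref{alg} is always correct. For a suitable $L$, its expected running time is
\[
O\left(\frac{\kappa}{\sqrt{\log(2+\kappa)}}+\log^2n\right).
\]
\end{theorem}

Combining Corollary~\ref{cor:lower} with Theorem~\ref{thm:upper} gives the following.

\begin{corollary}[Round complexity]
The round complexity of $k$-set agreement is $\widetilde\Theta(1+t/\sqrt{nk})$. If $t\ge n^\varepsilon\sqrt{nk}$ for a fixed $\varepsilon>0$, the two bounds differ by a factor $O(\sqrt{\log(2k)})$. If $k$ is also fixed, the round complexity is $\Theta(t/\sqrt{n\log n})$.
\end{corollary}

\section{Discussion}\label{sec:discussion}

We used flip interventions to carry the topological argument for set agreement over to randomized protocols. Allowing $k$ decisions divides the deterministic round complexity by $k$, but it divides the randomized complexity by only about $\sqrt k$. Up to logarithmic factors, no protocol improves on running $k$ separate consensus protocols.

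Our bounds do not match exactly in every regime. For growing $k$ there remains a factor $\sqrt{\log(2k)}$, which comes from encoding $k+2$ symbols by Gaussians. Further logarithmic factors remain when $t/\sqrt{nk}=n^{o(1)}$. We also leave open the step complexity in asynchronous shared memory, where \citet{ac} settled consensus. There a delayed process can later resume, so a sharp argument may need flips that can be undone.

\newpage
\appendix
\section*{Appendix}

Appendix~\ref{app:single} proves the single-round results, Appendix~\ref{app:lower} proves the lower bound, and Appendix~\ref{app:upper} analyzes the protocol.

\section{Proofs for Section~\ref{sec:single}}\label{app:single}

\subsection{Proposition~\ref{prop:flip}}

\begin{proof}
Weights at values of probability zero are irrelevant. After the intervention, coordinate $j$ equals $a\in\Omega$ with probability $\mu_j^{g_j}(a)\{1-f_j(a)\}=\mu'_j(a)$, and the coordinates remain independent. The intervention only creates blanks, so it cannot decrease $G$. The number of flips is the increase in the number of blanks.
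\end{proof}

\subsection{Lemma~\ref{lem:local}}

\begin{proof}
Convolving $\Phi$ in its second argument with a narrow Gaussian changes it by an arbitrarily small amount, uniformly. We may thus assume that its derivatives in that argument, up to order three, are bounded and jointly continuous. For $0\preceq\Sigma\preceq I$, put
\[
\Gamma_\theta(c,\Sigma)=\bbE\,\Phi(\theta,c+\Sigma^{1/2}Z),\qquad J=\nabla_c\Gamma_\theta(c,\Sigma)\in\bbR^{3\times N}.
\]
We start from $c\equiv0$ and $\Sigma\equiv I$, and repeatedly update these functions of $\theta$ with a small step size $\eta\in(0,1)$.

\medskip\noindent\textbf{One update.}
For $v=\Sigma^{1/2}y$ with $|y|\le1$, set
\[
c'=c+\eta v,\qquad\Sigma'=\Sigma-\eta^2vv^\top .
\]
Then $0\preceq\Sig'\preceq\Sigma$. With $\zeta\sim N(0,1)$, we have $\Gamma_\theta(c,\Sigma)=\bbE\,\Gamma_\theta(c+\eta\zeta v,\Sigma')$, and likewise for the gradient. Expand around $(c,\Sigma')$ in the first argument. Since $\bbE\zeta=0$ and $\bbE\zeta^2=1$, the second-order terms cancel, and
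\begin{equation}\label{eq:taylor}
\Gamma_\theta(c',\Sigma')-\Gamma_\theta(c,\Sigma)
=\eta\,\nabla_c\Gamma_\theta(c,\Sigma')v+O(\eta^3)=\eta Jv+O(\eta^3).
\end{equation}
The constants depend only on $\Phi$.

\medskip\noindent\textbf{A continuous direction.}
We claim that there is $\gamma>0$, depending only on $k$ and $N$, with the following property. For any continuous $c(\theta)$ and $0\preceq\Sigma(\theta)\preceq I$, there is a continuous $y(\theta)$ in the unit ball such that $v=\Sigma^{1/2}y$ satisfies
\begin{equation}\label{eq:direction}
|Jv|\le\eta^2\ \text{ everywhere},\qquad |v|\ge\gamma\ \text{ wherever }\tr\Sigma\ge k+5 .
\end{equation}
Take a Freudenthal triangulation of $\Delta$. These triangulations can be arbitrarily fine, and each vertex lies in at most $(k+1)!$ maximal faces. We define vectors $y_u$ at the vertices $u$, one at a time. If $\tr\Sigma(u)<k+4$, set $y_u=v_u=0$.

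Otherwise, at least $k+4$ eigenvalues of $\Sigma(u)$ are at least $1/N$. The span of their eigenvectors contains a $(k+1)$-dimensional subspace $E_u\subseteq\ker J(u)$. Draw $v_u$ uniformly from the sphere of radius $N^{-1/2}$ in $E_u$. In any maximal face containing $u$, the previously chosen vectors span at most $k$ dimensions. Hence some unit vector $e\in E_u$ is orthogonal to them, and $v_u$ is at distance at least $|\langle e,v_u\rangle|$ from their span. Choose $\gamma_0=\gamma_0(k,N)>0$ so that
\[
\bbP\{|\langle e,v_u\rangle|<\gamma_0\}<1/(k+1)!.
\]
By a union bound, we can fix $v_u$ at distance at least $\gamma_0$ from all these spans. By the eigenvalue bound, $v_u=\Sigma(u)^{1/2}y_u$ for some $y_u$ with $|y_u|\le1$.

Now set $y(\theta)=\sum_u\lambda_u(\theta)y_u$. If the mesh is fine, a point with $\tr\Sigma\ge k+5$ lies in a maximal face whose vertices all have trace at least $k+4$. The corresponding $v_u$ have norm at most one and Gram determinant at least $\gamma_0^{2(k+1)}$. Every convex combination of them therefore has norm at least $2\gamma$, for some $\gamma=\gamma(k,N)>0$. As the mesh tends to zero, uniform continuity shows that $v(\theta)-\sum_u\lambda_u(\theta)v_u$ and $J(\theta)v(\theta)$ both tend to zero uniformly. This proves \eqref{eq:direction}.

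\medskip\noindent\textbf{Iteration.}
Perform $\lceil N/(\eta\gamma)^2\rceil$ updates with such directions. At each $\theta$, the trace never increases, and it drops by at least $\eta^2\gamma^2$ whenever it is at least $k+5$. It therefore ends at most $k+5$. By \eqref{eq:taylor} and \eqref{eq:direction}, each update changes $\Gamma_\theta$ by $O(\eta^3)$, so the total change is $O(\eta)$. Taking $\eta$ small and $A=\Sigma^{1/2}$ completes the proof.
\end{proof}

\subsection{Helper lemma: a Gaussian encoding}

Let $\mathcal M$ be the set of laws on $\overline\Omega$ with at most $k+1$ atoms in $\Omega$. The next lemma writes each such law as an average of laws that depend in a Lipschitz way on a Gaussian vector, and that are often point masses.

\begin{lemma}\label{lem:encode}
There are $\beta>0$ with $1/\beta\lesssim\sqrt{\log(2k)}$, laws $\mu^g$, and numbers $\chi(\mu,g)\in[0,1]$, defined for $\mu\in\mathcal M$ and $g\in\bbR^{\overline\Omega}$, with the following properties. Both $\mu^g$ and $\chi(\mu,g)$ are jointly continuous, and Lipschitz in $g$ uniformly in $\mu$. Moreover:
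\begin{enumerate}
\item[(a)] $\bbE\mu^Z=\mu$, every atom of $\mu^g$ is an atom of $\mu$, and $\bbE\chi(\mu,Z)\ge1/64$.
\item[(b)] Let $B$ be a closed ball of radius $\rho$, and let $\mu'$ be the overlap law of $\{\mu^g:g\in B\}$. Then $\mu'(\bot)\le\mu^g(\bot)+4\rho/\beta$ for every $g\in B$.
\item[(c)] If in addition $\rho\le\beta$ and $\chi(\mu,g)>0$ for some $g\in B$, then $\mu'$ is a point mass.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=k+2$, and let $H(z)$ be the probability that a standard Gaussian exceeds $z$. Define $z_a\in(0,\infty]$, $z_*$ and $\beta$ by
\[
H(z_a)=\frac{\mu(a)}4,\qquad H(z_*)=\frac1{8K},\qquad 4\beta=\frac{\log2}{z_*+2}.
\]
Then $z_*\le\sqrt{2\log(8K)}$, which gives the bound on $1/\beta$. For $a\in\overline\Omega$, put
\[
d_a(g)=\min\Big\{g_a-z_a,\ \min_{b\ne a}(z_b-g_b)\Big\},\qquad
\psi_a=\min\{1,(d_a/\beta)_+\}.
\]
At most one $d_a(g)$ is positive. Hence each $\psi_a$, and also $\Psi=\sum_a\psi_a=\max_a\psi_a$, is $1/\beta$-Lipschitz with values in $[0,1]$. Since $\bbE\psi_a(Z)\le\mu(a)/4$,
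\[
\nu(a)=\frac{\mu(a)-\bbE\psi_a(Z)}{1-\bbE\Psi(Z)}
\]
is a law whose atoms are atoms of $\mu$. Define
\[
\mu^g(a)=\psi_a(g)+\{1-\Psi(g)\}\nu(a),\qquad
\chi(\mu,g)=\min\Big\{1,\big(\max_ad_a(g)/\beta-3\big)_+\Big\}.
\]
The thresholds $z_a$ are continuous in $\mu$ as maps into $(0,\infty]$. The regularity claims and the first two parts of (a) follow.

For the last part of (a), recall that the Gaussian hazard rate $-H'/H$ is increasing and is at most $z+1$ for $z\ge0$. Thus a shift of $4\beta$ from any $z\le z_*$ changes $H$ by a factor of at most two. Summing over the at most $K$ atoms of $\mu$,
\[
\sum_bH(z_b-4\beta)\le\sum_b2\Big\{\frac{\mu(b)}4+\frac1{8K}\Big\}\le\frac34 .
\]
If $\mu(a)\ge1/(2K)$, then $z_a\le z_*$, so
\[
\bbP\{d_a(Z)\ge4\beta\}\ge\tfrac14H(z_a+4\beta)\ge\mu(a)/32 .
\]
These events are disjoint, $\chi=1$ on each, and such atoms have total mass at least $1/2$. This proves (a).

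For (b), we have
\[
\mu'(\bot)-\mu^g(\bot)=\sum_{a\in\Omega}\{\mu^g(a)-\mu'(a)\}
\le\sum_a\Big\{\psi_a(g)-\min_B\psi_a\Big\}+\Big\{\max_B\Psi-\Psi(g)\Big\}.
\]
The last sum has at most one nonzero term, and each difference in braces on the right is at most $2\rho/\beta$.

For (c), some $a$ has $d_a(g)>3\beta$. Then $d_a\ge\beta$ throughout $B$, so every law in the family is the point mass at $a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:select}}

\begin{proof}
For $z\in\overline\Omega^n$, let $G_u(z)$ be the maximum of $s_u$ over all ways of filling the blanks of $z$. This function is monotone. For a product law $\mu$, define
\[
W(\theta,\mu)=\sum_u\lambda_u(\theta)\,\mu(G_u)\in[0,1],
\]
using the barycentric coordinates of $T$. This function is continuous and is linear in each factor $\mu_j$. By hypothesis, $W(\theta,P)\ge p$.

\medskip\noindent\textbf{Step 1: small supports.}
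Start from the constant family $\mu(\theta)=P$, and treat $j=1,\dots,n$ in turn. At each vertex $w$ of an auxiliary fine triangulation, linearity gives a value $a_w\in\Omega$ such that replacing $\mu_j(w)$ by the point mass at $a_w$ does not decrease $W\{w,\mu(w)\}$. Redefine $\mu_j(\theta)$ as the barycentric mixture of these point masses. By uniform continuity, the loss in $W$ is uniformly as small as we wish. We obtain a continuous family with $\mu_j(\theta)\in\mathcal M$, no mass on $\bot$, and
\[
W\{\theta,\mu(\theta)\}\ge p-n^{-3}/2 .
\]

\medskip\noindent\textbf{Step 2: one stage of rounding.}
Set
\[
\ell^2=24\log(2n),\qquad\delta=(2n)^{-5},\qquad Q=(k+5)\ell^2/\beta^2,
\]
so that $1\le Q\lesssim k\log(2n)\log(2k)$. We maintain continuous functions $\mu_j(\theta)\in\mathcal M$ and $\omega_j(\theta)\in[0,1]$, and numbers $m,b,q$, such that for all $\theta$:
\begin{enumerate}
\item[(i)] $\mu_j(\theta)$ is a point mass whenever $\omega_j(\theta)<1$;
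\item[(ii)] $\sum_j\omega_j(\theta)\le m$, \ $\sum_j\mu_j(\theta)(\bot)\le b$, \ and $W\{\theta,\mu(\theta)\}\ge q$.
\end{enumerate}
Initially, $\omega_j\equiv1$ and $(m,b,q)=(n,0,p-n^{-3}/2)$. We show that if $m\ge2^{16}Q$, then we can pass to
\begin{equation}\label{eq:stage}
(m',b',q')=\Big(\tfrac{127}{128}m,\ b+5\sqrt{mQ},\ q-2\delta\Big).
\end{equation}

We mostly suppress $\theta$. For $g=(g_1,\dots,g_n)$ with $g_j\in\bbR^{\overline\Omega}$, let
\[
\Phi_1=W\Big(\theta,\bigotimes_j\mu_j^{g_j}\Big),\qquad
\Phi_2=\sum_j\mu_j^{g_j}(\bot),\qquad
\Phi_3=\sum_j\omega_j\{1-\chi(\mu_j,g_j)\}.
\]
By Lemma~\ref{lem:encode}(a) and multilinearity, their means under a standard Gaussian are respectively at least $q$, at most $b$, and at most $63m/64$. Apply Lemma~\ref{lem:local} to $(\Phi_1,\Phi_2,\Phi_3)$. Let $c_j$ and $A_j$ be the rows of $c$ and $A$ that belong to $g_j$. Let $B_j$ be the closed ball with center $c_j$ and radius $\rho_j=\ell\|A_j\|_F$, and put $B=\prod_jB_j$. By Cauchy--Schwarz,
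\begin{equation}\label{eq:cs}
\sum_j\omega_j\rho_j/\beta\le\sqrt{mQ}.
\end{equation}

When $A_j\ne0$, the variable $|A_jZ|^2/\|A_j\|_F^2$ is a convex combination of squared standard Gaussians. Jensen's inequality gives $\bbE\exp\{|A_jZ|^2/(4\|A_j\|_F^2)\}\le\sqrt2$. Therefore
\[
\bbP(c+AZ\notin B)\le\sqrt2\,ne^{-\ell^2/4}\le\delta .
\]
Now $\Phi_1\in[0,1]$, $\Phi_2,\Phi_3\in[0,n]$, and $(n+1)\delta\le1$. Conditioning on $c+AZ\in B$ thus yields
\begin{equation}\label{eq:box}
\max_B\Phi_1\ge q-2\delta,\qquad\min_B\Phi_2\le b+1,\qquad\min_B\Phi_3\le\tfrac{63}{64}m+1 .
\end{equation}

We now flip. Let $\mu'_j$ be the overlap law of $\{\mu_j^{g_j}:g_j\in B_j\}$, and let
\[
\omega_j'=\omega_j\min\Big\{1,\ 1-\max_{g_j\in B_j}\chi(\mu_j,g_j)+\rho_j/\beta\Big\}.
\]
Both are continuous in $\theta$, because the centers and radii of the balls are. Also, $\mu_j'\in\mathcal M$.

To check (i), suppose $\omega_j'<1$. If $\omega_j<1$, then $\mu_j$ is a point mass and $\mu'_j=\mu_j$. Otherwise, $\rho_j<\beta$ and $\chi$ is positive somewhere in $B_j$, so Lemma~\ref{lem:encode}(c) applies.

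To check (ii), first note that Proposition~\ref{prop:flip} and \eqref{eq:box} give $W(\theta,\mu')\ge q-2\delta$. Next, only coordinates with $\omega_j=1$ can be flipped. Hence Lemma~\ref{lem:encode}(b), \eqref{eq:cs} and \eqref{eq:box} give
\[
\sum_j\mu'_j(\bot)\le b+1+4\sqrt{mQ}\le b+5\sqrt{mQ}.
\]
Finally, since $m\ge2^{16}Q$,
\[
\sum_j\omega'_j\le\min_B\Phi_3+\sqrt{mQ}\le\tfrac{63}{64}m+1+\tfrac{m}{256}\le\tfrac{127}{128}m .
\]
This establishes \eqref{eq:stage}.

\medskip\noindent\textbf{Step 3: choosing the coins.}
Repeat Step 2 until $m<2^{16}Q$, which takes at most $n$ stages. Using $m\le n$ and summing a geometric series, we end with
\[
m\le256\sqrt{nQ},\qquad b\le1280\sqrt{nQ},\qquad q\ge p-n^{-3}/2-2n\delta\ge p-n^{-3}.
\]
Choose a subdivision $T'$ of $T$ such that every $\omega_j$ varies by less than $1/2$ on each face. At a vertex $w$ of $T'$, the number $W\{w,\mu(w)\}$ is an average. Hence there are a vertex $u(w)$ in the $T$-carrier of $w$ and an atom $z$ of $\mu(w)$ with $G_{u(w)}(z)\ge q$. Let $x(w)$ be a maximizing completion of $z$. This proves the first claim.

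Fix a face $\tau$ of $T'$ and a point $\theta_0$ in it. If $\omega_j(\theta_0)\le1/2$, then $\mu_j$ is a point mass throughout the face. By continuity it is the same point mass throughout. Unless it sits at $\bot$, all $x(w)$ with $w\in\tau$ agree in coordinate $j$. At most $2m$ coordinates have $\omega_j(\theta_0)>1/2$, and at most $b$ are point masses at $\bot$. Since $2m+b\le1792\sqrt{nQ}$, the second claim follows.
\end{proof}

\section{Proofs for Section~\ref{sec:lower}}\label{app:lower}

\subsection{Helper results}

A \emph{configuration} records the inputs, the live processes, and their views. For a configuration $C$ after round $r\le R$, let $s_r(C)$ be the least probability of success by round $R$, over all adversaries that keep the total number of crashes at most $t$. For $r<R$, let $s_r(C,x)$ be the minimum of $s_{r+1}$ over the configurations that the adversary can produce from $C$ when the next coins are $x\in\Omega^n$. Coins of crashed processes are ignored. Backward induction in this finite game gives
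\[
s_r(C)=\bbE\,s_r(C,X),\qquad s_R(C)\in\{0,1\},
\]
where $X$ is the vector of fresh coins.

The following lemma lets processes switch between neighboring executions at staggered locations.

\begin{lemma}\label{lem:stagger}
Let $T'$ be a triangulation of $\Delta$, with barycentric coordinates $\lambda_w$. For each process $i$, put
\[
\tau_i(\theta)=\Big\{w:\lambda_w(\theta)>\frac{i}{(n+1)(k+1)}\Big\}.
\]
These sets are contained in the carrier of $\theta$ and have a common element. Moreover, $T'$ has a subdivision $T''$ such that, on each face of $T''$, all but at most $k+1$ of the maps $\tau_i$ are constant.
\end{lemma}

\begin{proof}
A vertex with $\lambda_w(\theta)\ge1/(k+1)$ lies in every $\tau_i(\theta)$. Choose $T''$ so that each $\lambda_w$ varies by less than $1/\{(n+1)(k+1)\}$ on each face. At most $k+1$ of the $\lambda_w$ are nonzero on a given face, and each crosses the threshold of at most one process there.
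\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}
Take the constant in \eqref{eq:h} large enough that $h\ge k+1$. Then take $c$ small enough that the hypothesis implies $2(R+1)h\le t$. In particular, $R<n$. Suppose, for a contradiction, that there is $p>n^{-2}$ with $s_0(C)\ge p$ for every initial configuration $C$ with inputs in $\{0,\dots,k\}$.

For $r=0,\dots,R$, we construct a triangulation $T_r$ and attach to each vertex $u$ a configuration $C_u$ after round $r$. For a face $\sigma$, let $F(\sigma)$ be the set of processes that fail to be live with one and the same view in all $C_u$, $u\in\sigma$. We maintain three properties:
\begin{enumerate}
\item[(a)] all inputs in $C_u$ belong to $\supp(u)$;
\item[(b)] $s_r(C_u)\ge p-rn^{-3}$;
\item[(c)] $|F(\sigma)|\le(2r+1)h$ for every face $\sigma$.
\end{enumerate}

\medskip\noindent\textbf{Initial configurations.}
Apply Lemma~\ref{lem:stagger} to the undivided simplex, and call the subdivision $T_0$. At a vertex $u$, give process $i$ the input $\min\tau_i(u)$. Properties (a)--(c) hold.

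\medskip\noindent\textbf{One round.}
Given $T_r$ with $r<R$, apply Theorem~\ref{thm:select} to the objectives $s_r(C_u,\cdot)$. Label each vertex $w$ of the resulting subdivision $T'$ with the configuration $C_{u(w)}$ and the coins $x(w)$. For a face $\tau$ of $T'$, let $F'(\tau)$ be the set of processes that fail to be live with the same view and the same coin at all vertices of $\tau$. This set grows with $\tau$. Each $\tau$ lies in a face $\sigma$ of $T_r$, and $u(w)\in\sigma$ for all $w\in\tau$. Therefore
\[
|F'(\tau)|\le|F(\sigma)|+h\le(2r+2)h\le t .
\]

Apply Lemma~\ref{lem:stagger} to $T'$, and call the subdivision $T_{r+1}$. Let $\theta$ be one of its vertices, let $\tau$ be the $T'$-carrier of $\theta$, and pick $w\in\bigcap_i\tau_i(\theta)$. Define the new configuration at $\theta$ by running one round from $C_{u(w)}$ with coins $x(w)$, as follows:
\begin{itemize}
\item crash every live process in $F'(\tau)$;
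\item deliver the message from $j$ to $i$ exactly when $j\notin F'\{\tau_i(\theta)\}$.
\end{itemize}
This move is legal. A sender whose message is delivered is live at $w$, because $w\in\tau_i(\theta)$. A sender outside $F'(\tau)$ has all its messages delivered, because $\tau_i(\theta)\subseteq\tau$. Afterwards, the set of all crashed processes is $F'(\tau)$, which has size at most $t$.

Property (a) holds because $\supp\{u(w)\}\subseteq\supp(w)\subseteq\supp(\theta)$. Property (b) holds because every legal move gives
\[
s_{r+1}\ge s_r\{C_{u(w)},x(w)\}\ge p-(r+1)n^{-3}.
\]
For (c), observe that the new view of a surviving process $i$ depends only on the set $\tau_i(\theta)$, and not on the choice of $w$. Indeed, $i$ hears exactly those senders that are live with the same view and coin across this set. Consider a face of $T_{r+1}$ inside a face $\tau$ of $T'$. Every process outside $F'(\tau)$ survives at all its vertices, and all but $k+1$ of them have a constant $\tau_i$ there. So at most $(2r+2)h+k+1\le(2r+3)h$ processes are exceptional.

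\medskip\noindent\textbf{The contradiction.}
At time $R$, property (b) gives $s_R(C_u)>0$, so every $C_u$ is successful. For each face $\sigma$ of $T_R$, choose a process outside $F(\sigma)$, which is possible since $|F(\sigma)|\le t<n$. This process makes the same decision in all $C_u$ with $u\in\sigma$. Color the barycenter of $\sigma$ with that decision.

Decisions are inputs, so by (a) this coloring of the barycentric subdivision satisfies the hypothesis of Sperner's lemma. Hence there are faces $\{u\}=\sigma_0\subset\sigma_1\subset\dots\subset\sigma_k$ with $k+1$ distinct colors. Each of these colors is the decision of a live process in the single configuration $C_u$. This contradicts the success of $C_u$.
\end{proof}

\subsection{Corollary~\ref{cor:lower}}

\begin{proof}
Let $R+1$ be the integer part of the bound in Theorem~\ref{thm:lower}. If $R\ge0$, then for some inputs and adversary, an always correct protocol has running time at least $R+1$ with probability at least $1-n^{-2}\ge3/4$. In any case, a process that decides before communicating must decide its own input. At least one round is therefore needed when $k+1$ distinct inputs are present.
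\end{proof}

\section{Proofs for Section~\ref{sec:upper}: Theorem~\ref{thm:upper}}\label{app:upper}

\begin{proof}
\textbf{Correctness.}
Fix a group. Call an instance \emph{settled} if all live members hold the same bit, and \emph{open} otherwise. If an instance is settled at the start of a phase, then the survivors commit to its bit in that phase, and it remains settled.

Survivors of a round hear one another, so proposals in the same instance and phase never conflict. If a process commits to $b$, then every survivor of that round proposed $b$ and sets its bit to $b$. Thus all commitments in an instance coincide.

A member that survives step 1 was heard by everyone, so its instance starts settled at $1$. The index in step 3 therefore exists. Now suppose that some process commits to $1$ in instance $j$. Then no one commits to $0$ there in the first phase. Hence each survivor of the first round 2(b) heard from a member that did not propose $0$. That member had received a bit $1$, and with it the input of $j$. So every announcer knows the input it must announce. Each group announces at most one value, which proves correctness.

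\medskip\noindent\textbf{Progress in one phase.}
Consider a group of size $m$, and let $N$ be the number of live members at the start of round 2(c). A phase without crashes settles every instance, because all members receive the same messages. Consequently, at most $16L+2$ phases start with an open instance and have $N<16L$.

Suppose $N\ge16L$. Among the instances that were open at the start of the phase, say that one has type $1$ if some member proposed $1$, and type $0$ otherwise. If all survivors obtain the phase coin $b$, then every instance of type $b$ becomes settled. Give the phase the more common type, breaking ties arbitrarily. This type is determined before the random bits are drawn.

By Stirling's formula, there is an absolute constant $C_0$ such that fewer than $N/2-\sqrt{LN}$ of the $N$ bits are ones with probability at least $e^{-C_0L}$. We have $N_i\ge N$, and $y/2-\sqrt{Ly}$ increases for $y\ge L$. On this event, all survivors therefore obtain coin $0$, whatever the adversary does. So a phase of type $0$ halves the number of open instances with conditional probability at least $e^{-C_0L}$.

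Call the phase \emph{costly} if more than $\sqrt{LN}$ members crash in it. With probability at least $1/2$, at least $N/2$ of the bits are ones. Suppose this happens in a phase that is not costly, with $f_1$ crashes before round 2(c) and $f_2$ during it. Then each survivor $i$ receives at least
\[
N/2-f_2\ge(N+f_1)/2-\sqrt{LN}\ge N_i/2-\sqrt{LN_i}
\]
ones, and obtains coin $1$. So, with conditional probability at least $1/2$, a phase of type $1$ is costly or halves the number of open instances.

\medskip\noindent\textbf{Counting phases.}
Put $f=tm/n<m$. Let $S$ be the number of phases that the group starts with an open instance and with at most $f$ crashes so far. There can be at most $1+\log_2m$ halvings.

Suppose a costly phase reduces the number of live members from $N^-$ to $N^+$. Then $N^--N^+\ge\max\{\sqrt{LN^+},4L\}$, which implies $\sqrt{N^-}-\sqrt{N^+}\ge\sqrt L/4$. All counted phases but the last end with at most $f$ crashes. Hence the number of costly counted phases is at most
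\[
1+\frac{4(\sqrt m-\sqrt{m-f})}{\sqrt L}\le1+\frac{4f}{\sqrt{mL}}\lesssim1+\frac\kappa{\sqrt L},
\]
where we used $m\le2n/k$.

Consider any sequence of trials in which each succeeds with conditional probability at least $q$, and at most $M$ can succeed. By binomial domination and Chernoff's bound, the number of trials exceeds an integer $y\ge2M/q$ with probability at most $e^{-qy/8}$. Apply this to the counted phases of each type, and take a union bound over the $k$ groups. This gives
\[
\bbE\max_{\text{groups}}S\lesssim L+e^{C_0L}\log n+\kappa/\sqrt L .
\]

In every execution, some group loses at most a fraction $t/n$ of its members. After its $S$ counted phases, all its instances are settled. A member that never crashes then commits within one more phase and announces to everyone. The running time is therefore $O(1+\max S)$.

Finally, choose $L=\max\{1,(\log\kappa)/(4C_0)\}$. Then $L$ is of order $\log(2+\kappa)$, and
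\[
e^{C_0L}\log n\lesssim(1+\kappa^{1/4})\log n\lesssim\sqrt\kappa+\log^2n .
\]
Since $L+\sqrt\kappa\lesssim1+\kappa/\sqrt{\log(2+\kappa)}$, the stated bound follows.
\end{proof}

\end{document}
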